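\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand\R{{\mathbb R}}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\M{{\mathcal M}}
\newcommand\ep{\varepsilon}
\newcommand\dist{{\rm dist}}
\newcommand\ind{{\bf 1}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Comment}{Comment}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Conditioned local limit theorems for the Left Random Walk on $GL_d(\R)$ under a second moment condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A_n=\ep_n\cdots\ep_1$ be a product of iid random matrices of $GL_d(\R)$, $d\ge2$, whose law $\mu$ is strongly irreducible and proximal, with zero Lyapunov exponent. We study the walks $y+\log\|A_nx\|$ and $y+\log\|A_n\|$, killed when they become negative. Assuming only a moment of order $2$, we prove that the survival probability is of exact order $n^{-1/2}$, with a Rayleigh limit law, and we obtain the conditioned local limit theorem and the local asymptotics of the exit time, both of order $n^{-3/2}$. These results were known for $\log\|A_nx\|$ under an exponential moment. The order $2$ cannot be lowered.
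\end{abstract}

\section{Introduction}

Fix $d\ge2$ and a probability measure $\mu$ on $G=GL_d(\R)$. Given iid matrices $(\ep_n)_{n\ge1}$ with law $\mu$, set $A_0={\rm Id}$ and $A_n=\ep_n\cdots\ep_1$. The symbol $\|\cdot\|$ stands for the Euclidean norm and for the associated operator norm, and $N(g)=\max(\|g\|,\|g^{-1}\|)$. The measure $\mu$ has a moment of order $p$ if $\log N\in{\mathbb L}^p(\mu)$, and an exponential moment if some positive power of $N$ is integrable.

We always suppose that $\mu$ is strongly irreducible and proximal. This means that the closed semigroup generated by its support preserves no finite union of nonzero proper subspaces, and contains a matrix with a simple eigenvalue of strictly largest modulus. The projective space $X=P(\R^d)$ then carries exactly one $\mu$-invariant probability $\nu$ (see \cite{BL}). Under a first moment, $n^{-1}\log\|A_n\|$ converges almost surely to the Lyapunov exponent $\lambda_\mu$ (Furstenberg and Kesten \cite{FK}). Under a second moment, Benoist and Quint \cite{BQ} showed that, for each unit vector $x$, $n^{-1/2}(\log\|A_nx\|-n\lambda_\mu)$ is asymptotically normal, with a variance $s^2>0$ that does not depend on $x$.

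This paper deals with the centered case $\lambda_\mu=0$ and with the trajectories that stay above a barrier. For $y\ge0$, let $\tau$ be the first time at which $y+\log\|A_nx\|$ is negative. The problem is to find equivalents of
\begin{equation}\label{three}
\PP(\tau>n),\qquad \PP\big(\tau>n,\ y+\log\|A_nx\|\in[a,b]\big),\qquad \PP(\tau=n).
\end{equation}
We first recall what is known.

For a centered non-lattice random walk on $\R$, a finite variance is enough. The first quantity in \eqref{three} is then of order $n^{-1/2}$ and the other two are of order $n^{-3/2}$; see Kozlov \cite{Ko}, Bolthausen \cite{Bo}, Caravenna \cite{Ca}, Vatutin and Wachtel \cite{VW} and Doney \cite{Do}. These works rely on the Wiener-Hopf factorization or on the fact that the reversed walk is again a random walk. Neither is available for $d\ge2$.

When $\mu$ has an exponential moment, Grama, Le Page and Peign\'e \cite{GLP} obtained the equivalent of $\PP(\tau>n)$ and the conditioned central limit theorem, under an additional condition on the support. The two local problems were solved by Grama, Quint and Xiao \cite{GQX1,GQX2}, again under an exponential moment. In \cite{GQX1} they construct a ``target harmonic measure'' by studying the reversed walk, whose increments depend on its whole future. In \cite{GQX2} they combine this construction with the spectral theory of Le Page \cite{LP}. To our knowledge, these are the best results to date.

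Much less is known about local estimates under polynomial moments. Even without a barrier, the local limit theorem for $\log\|A_n\|$ in \cite{GQX3} assumes an exponential moment, while the one of Dinh, Kaufmann and Wu \cite{DKW}, which needs only a second moment, concerns $2\times2$ matrices. On the other hand, Cuny, Dedecker, Merlev\`ede and Peligrad \cite{CDMP}, building on Jirak \cite{Ji}, proved Berry-Esseen bounds without any spectral gap. (The optimal rates have since been obtained in \cite{CSXZ}.) Their idea is to cut the product into blocks and to freeze every other block. Since the projective chain forgets its starting point while crossing a frozen block, the remaining blocks contribute almost independently, and the characteristic function is bounded by a product. The number of matrices left free in each block is adjusted to the frequency.

\smallskip

We use this idea to solve the three problems in \eqref{three} under the same moment condition as on the real line. Assuming that $\mu$ has a moment of order $2$, we show that:
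\begin{itemize}
\item $\PP(\tau>n)$ has an equivalent of order $n^{-1/2}$, and the surviving walk has a Rayleigh limit law;
\item the two local probabilities in \eqref{three} have equivalents of order $n^{-3/2}$, and a target function of the direction of $A_nx$ may be included;
\item the same holds with $\|A_n\|$ in place of $\|A_nx\|$.
\end{itemize}
As far as we know, the local results for $\|A_n\|$ are new even when $\mu$ has finite support.

There are two main points in the proof. First, the blocking of \cite{CDMP} gives a local estimate that remains valid when all the later matrices are frozen. It can therefore be combined with a survival event of small probability (see Comment \ref{comm}). Second, we obtain the target measure from a ratio limit theorem for the forward walk reflected at its minimum, so that no harmonic function of the reversed walk is needed. We also use two estimates of P\'eneau \cite{Pe}, recalled in \eqref{contr} and \eqref{reg}.

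\smallskip

Section \ref{results} contains the statements and Section \ref{proofs} their proofs. Three technical lemmas are established in Section \ref{TL}.

\smallskip

We write $a\ll b$ when $a\le Cb$ for a constant $C$ that does not depend on the time, the starting point or the starting height. We write $\E(Y;B)$ for $\E(Y\ind_B)$, and ${\mathcal N}$ denotes a standard normal variable. A point of $X$ is identified with either of its two unit vectors whenever the sign plays no role, and $\dist$ is the sine of the angle between two lines.

\section{Conditioned limit theorems}\label{results}

To treat vectors and matrices together, let $\M$ be the set of real $d\times d$ matrices of norm $1$, invertible or not. For $h\in\M$ and $y\ge0$, define
\[
S_{n,h}=\log\|A_nh\|,\qquad h_n=\frac{A_nh}{\|A_nh\|},\qquad \tau_{h,y}=\inf\{n\ge1:\ y+S_{n,h}<0\}.
\]
Then $(h_n)$ is a Markov chain on $\M$, and $|S_{n,h}-S_{n-1,h}|\le\log N(\ep_n)$. The choice $h={\rm Id}$ gives $\log\|A_n\|$. We identify a unit vector $x$ with the matrix whose first column is $x$ and whose other columns vanish, so that $S_{n,x}=\log\|A_nx\|$. Let
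\[
c_0=\frac1s\sqrt{\frac2\pi}\,,\qquad \psi(u)=u\,{\rm e}^{-u^2/2}\,\ind_{u\ge0}\,.
\]
In the two theorems, $(y_n)$ is any positive sequence with $y_n=o(\sqrt n)$. The terms $o(1)$ tend to $0$ as $n\to\infty$, uniformly in $h\in\M$, $\bar x\in X$ and $y\in[0,y_n]$.

\begin{Theorem}\label{T1}
Let $\mu$ be strongly irreducible and proximal, with a moment of order $2$ and $\lambda_\mu=0$. Then the limit
$V(h,y)=\lim_{n}\E(y+S_{n,h};\tau_{h,y}>n)$
exists and satisfies $V(h,y)=\E(V(h_1,y+S_{1,h});\tau_{h,y}>1)$. Moreover $V(h,y)\ll1+y$, and $V(h,y)/y\to1$ as $y\to\infty$, uniformly in $h$. For all $n\ge1$ and $y\ge0$,
\begin{equation}\label{tail}
\PP(\tau_{h,y}>n)\ll\frac{1+y}{\sqrt n}\,,
\end{equation}
and for every bounded Lipschitz function $\phi$,
\begin{equation}\label{cclt}
\sqrt n\,\E\Big(\phi\Big(\frac{y+S_{n,h}}{s\sqrt n}\Big);\tau_{h,y}>n\Big)=c_0V(h,y)\int\phi(u)\psi(u)\,du+(1+y)\,o(1).
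\end{equation}
\end{Theorem}

Our main result is the following local version.

\begin{Theorem}\label{T2}
Under the assumptions of Theorem \ref{T1}, there is a nonzero Radon measure $\rho$ on $X\times[0,\infty)$ such that, for every continuous compactly supported function $f$ on $X\times\R$,
\begin{equation}\label{cllt}
n^{3/2}\,\E\big(f(A_n\bar x,\,y+S_{n,h});\tau_{h,y}>n\big)=\frac{2\,V(h,y)}{\sqrt{2\pi}\,s^3}\,\rho(f)+(1+y)\,o(1).
\end{equation}
For all $n\ge1$ and $y,r\ge0$,
\begin{equation}\label{upper}
\PP\big(\tau_{h,y}>n,\ y+S_{n,h}\in[r,r+1]\big)\ll\frac{(1+y)(1+r)}{n^{3/2}}\,.
\end{equation}
Finally,
\begin{equation}\label{exit}
n^{3/2}\,\PP(\tau_{h,y}=n)=\frac{V(h,y)}{\sqrt{2\pi}\,s}+(1+y)\,o(1).
\end{equation}
\end{Theorem}

\begin{Remark}
The measure $\rho$ is an averaged Green function seen from infinity: for every $w\in X$,
\begin{equation}\label{rho}
\rho(f)=\frac{s^2}2\lim_{t\to\infty}\frac1t\int_0^t\E\sum_{0\le k<\tau_{w,y}}f(A_kw,\,y+S_{k,w})\,dy .
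\end{equation}
It gives no mass to the sets $X\times\{z\}$ (see Step 5 of the proof). Hence \eqref{cllt} also holds for $f=\ind_{X\times[a,b]}$, which settles the second problem in \eqref{three}. No non-lattice condition is required.
\end{Remark}

\begin{Remark}
The order $2$ cannot be lowered. Multiply $\ep_k$ by ${\rm e}^{\zeta_k}$, where the $\zeta_k$ are iid, centered, of infinite variance and independent of the matrices. They may have all moments of order less than $2$. By Esseen's inequality for concentration functions \cite[Chapter III]{Pt}, for each $b>0$, the probability that $\zeta_1+\dots+\zeta_n$ lies in a given interval of length $b\sqrt n$ tends to $0$, uniformly in the interval. Conditioning on the original matrices and on the first $[n/2]$ variables $\zeta_k$, we get, for the new walk,
\[
\PP(\tau_{h,y}>n,\ y+S_{n,h}\le b\sqrt n)=o\big(\PP(\tau_{h,y}>[n/2])\big).
\]
So \eqref{cclt} cannot hold with a positive constant in place of $c_0V(h,y)$.
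\end{Remark}

\section{Proofs}\label{proofs}

\subsection{Proof of Theorem \ref{T1}}

\noindent{\it Step 0. Notations and preliminaries.} Let $W_0$ have law $\nu$ and be independent of $(\ep_k)$. Set $W_n=A_nW_0\in X$, $S_n=S_{n,W_0}$ and $\tau_y=\tau_{W_0,y}$. The chain $(W_n)$ is stationary, and it is ergodic because $\nu$ is unique. We have $\E S_n=n\lambda_\mu=0$ (see \cite{BL}) and $n^{-1}\E S_n^2\to s^2>0$ (see \cite[Theorem 4.11]{BQ}).

We shall use the following results of P\'eneau \cite{Pe}. There are $\alpha,\beta>0$ such that
\begin{equation}\label{contr}
\sup_{\bar x,\bar x'\in X}\PP\big(\dist(A_n\bar x,A_n\bar x')>{\rm e}^{-\alpha n}\big)\ll{\rm e}^{-\beta n},
\end{equation}
and
\begin{equation}\label{reg}
\sup_{\|v\|=1}\int_X\big(\log|\langle v,w\rangle|\big)^2\,d\nu(w)<\infty .
\end{equation}
The bound \eqref{contr} follows from \cite[Theorem 2]{Pe}, which needs no moment. The bound \eqref{reg} is the case $p=2$ of the regularity theorem of \cite{Pe}: under a moment of order $p$, the logarithm of the distance from a $\nu$-distributed line to a proper subspace is bounded in ${\mathbb L}^p$, uniformly in the subspace. Both bounds also hold for the law $\mu^*$ of the transpose $\ep_1^{\top}$ and its invariant measure $\nu^*$.

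Let $K_h=\sup_{n\ge0}\|A_n\|/\|A_nh\|$. Clearly
\begin{equation}\label{compare}
\sup_n|S_{n,h}-S_n|\le\log K_h+\log K_{W_0}.
\end{equation}
By Lemma \ref{L1}, the right-hand side is bounded in ${\mathbb L}^1$ uniformly in $h$, and $(S_{n,h}-S_n)_n$ is Cauchy in probability. So $\chi(h)=\lim_n\E S_{n,h}$ exists and is bounded. The Markov property gives $\chi(h)=\E(S_{1,h}+\chi(h_1))$. Therefore $S_{n,h}+\chi(h_n)$ is a martingale, with increments bounded by $\log N(\ep_n)+2\|\chi\|_\infty$. (For vectors, this decomposition is the one of \cite{BQ}.) Doob's inequality yields
\begin{equation}\label{doob}
\E\max_{k\le n}S_{k,h}^2\ll n .
\end{equation}
The invariance principle for stationary ergodic martingale differences \cite[Theorem 23.1]{Bi} applies to $S_n+\chi(W_n)$. In view of \eqref{compare},
\begin{equation}\label{ip}
\Big(\frac{S_{[nt],h}}{s\sqrt n}\Big)_{t\ge0}\ \text{converges in law to a standard Brownian motion, uniformly in $h$.}
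\end{equation}

In the next two steps we write $\tau=\tau_{h,y}$, $Y_k=y+S_{k,h}$ and $Z_k=Y_k+\chi(h_k)$. We stop the walk at a high level, as in Denisov and Wachtel \cite{DW} and Denisov, Sakhanenko and Wachtel \cite{DSW}. The function $\omega$ is the one of Lemma \ref{L2}.

\medskip

\noindent{\it Step 1. Proof of \eqref{tail} and construction of $V$.} For $a\ge1$, let $T=\inf\{k\ge0:Y_k>a\}$. By Lemma \ref{L2}(iii),
\begin{equation}\label{ET}
\E(T\wedge\tau)\ll(1+y)\,a .
\end{equation}
By Wald's identity, $\sum_{k\le T\wedge\tau}\log N(\ep_k)$ is integrable, so $\E Z_{T\wedge\tau}=Z_0$. Together with Lemma \ref{L2}(ii), this gives
\begin{equation}\label{ruin}
\E(Y_T;T<\tau)\ll1+y,\qquad\PP(T<\tau)\ll(1+y)/a .
\end{equation}
Since $\PP(\tau>n)\le\PP(T<\tau)+n^{-1}\E(T\wedge\tau)$, the choice $a=\sqrt n$ proves \eqref{tail}. In particular, $\tau$ is almost surely finite. Next,
\[
\E(Y_n;\tau>n)=Z_0-\E(Y_\tau;\tau\le n)-\E\chi(h_{\tau\wedge n}).
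\]
This quantity is within $2\|\chi\|_\infty+\omega(y)$ of $y$, and it converges to $V(h,y)=Z_0-\E Z_\tau$. The stated properties of $V$ follow, the harmonicity by dominated convergence.

We also have $\E(Z_T;T<\tau)=V(h,y)+\E(Z_\tau;T<\tau)$. Apply Lemma \ref{L2}(ii) at time $T$, and recall that $\omega(z)/z$ is nonincreasing. With \eqref{ruin}, we obtain
\begin{equation}\label{VT}
\big|\E(Y_T;T<\tau)-V(h,y)\big|\ll(1+y)\,\omega(a)/a .
\end{equation}

\medskip

\noindent{\it Step 2. Proof of \eqref{cclt}.} Fix $\delta\in(0,1/4)$ and take $a=\delta s\sqrt n$, with $n$ so large that $a\ge\max(1,y_n)$. Let
\[
\Omega_0=\{T<\tau,\ T\le\sqrt\delta\,n,\ Y_T\le2a\},\quad
\Omega_1=\{T\wedge\tau>\sqrt\delta\,n\},\quad
\Omega_2=\{T<\tau,\ Y_T>2a\}.
\]
By \eqref{ET}, $\sqrt n\,\PP(\Omega_1)\ll(1+y)\sqrt\delta$. On $\Omega_2$ we have $\log N(\ep_T)>a$ and $Y_T\le2\log N(\ep_T)$. So Wald's identity, \eqref{ET} and the second moment give
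\[
a\,\PP(\Omega_2)\le\E(Y_T;\Omega_2)\le2\,\E(T\wedge\tau)\,\E\big(\log N(\ep_1);\log N(\ep_1)>a\big)=(1+y)\,o(1).
\]
As $\{\tau>n\}\subset\Omega_0\cup\Omega_1\cup\Omega_2$, restricting the expectation in \eqref{cclt} to $\Omega_0$ changes the left-hand side by $(1+y)(O(\sqrt\delta)+o(1))$. From these bounds and \eqref{VT}, we also get
\begin{equation}\label{O0}
\E(Y_T;\Omega_0)=V(h,y)+(1+y)\big(O(\delta^{3/2})+o(1)\big).
\end{equation}

On $\Omega_0$, put $v=Y_T/(s\sqrt n)\in[\delta,2\delta]$ and $t=1-T/n\in[1-\sqrt\delta,1]$. By the strong Markov property, \eqref{ip} and the reflection principle, the conditional expectation of $\phi(Y_n/(s\sqrt n))\ind_{\tau>n}$ given the past up to time $T$ equals
\[
\frac1{\sqrt{2\pi t}}\int_0^\infty\phi(u)\big({\rm e}^{-(u-v)^2/(2t)}-{\rm e}^{-(u+v)^2/(2t)}\big)\,du+o(1),
\]
where the error is uniform. By \eqref{ruin}, this error contributes $(1+y)o(1)$ to \eqref{cclt}. The main term divided by $v$ tends to $\sqrt{2/\pi}\int\phi\psi$ as $(v,t)\to(0,1)$. We now use \eqref{O0}, and let $n\to\infty$ and then $\delta\to0$. \qed

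\subsection{Proof of Theorem \ref{T2}}

\noindent{\it Step 0. Notations and preliminaries.} We may assume that $f\ge0$. Choose $b\ge1$ such that $f$ vanishes outside $X\times[-b,b]$, and let $F(w,r)=\int_r^\infty f(w,z)\,dz$. This function is bounded, uniformly continuous, nonincreasing in $r$, and zero for $r\ge b$. Define
\[
L_n=-\min_{0\le k\le n}S_k,\qquad D_n=S_n+L_n=\max_{0\le k\le n}(S_n-S_k),\qquad \rho_n(f)=\E F(W_n,D_n).
\]
For $y\ge0$ we have $\{\tau_y>n\}=\{y\ge L_n\}$, so that
\begin{equation}\label{refl}
F(W_n,D_n)=\int_0^\infty f(W_n,y+S_n)\,\ind_{\tau_y>n}\,dy .
\end{equation}
By stationarity, the pair $(W_{n+1},\max_{1\le k\le n+1}(S_{n+1}-S_k))$ is distributed as $(W_n,D_n)$. Hence $\rho_n(f)$ and $\PP(D_n\le r)$ are nonincreasing in $n$. (Stationarity is used in a similar way for persistence problems in \cite{AGP}.) By \eqref{doob} and \eqref{ip},
\begin{equation}\label{EL}
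\E L_n\sim s\sqrt{2n/\pi}.
\end{equation}

We claim that, for $n\ge1$ and $r\ge0$,
\begin{equation}\label{Dn}
\PP(D_n\le r)\ll(1+r)/\sqrt n .
\end{equation}
Indeed, if $D_k\le r$, then every $y\in[r-S_k,r+1-S_k]$ satisfies $y\ge0$ and $\tau_y>k$. Applying Lemma \ref{L2}(iii) at the first visit to $[r,r+1]$, we get
\begin{align*}
n\,\PP(D_n\le r)&\le\int_0^\infty\E\,\#\{k\le n:\ k<\tau_y,\ y+S_k\in[r,r+1]\}\,dy\\
&\ll(1+r)\int_0^\infty\PP(L_n\ge y-r-1)\,dy=(1+r)(1+r+\E L_n).
\end{align*}
This proves \eqref{Dn} for $r\le\sqrt n$, and the other case is trivial.

Finally, we describe how the walk is restarted at a time $m$. Let $\widetilde W_m$ have law $\nu$ and be independent of all the other variables. For $k\ge m$, set
\[
H_k=\ep_k\cdots\ep_{m+1},\qquad\widetilde W_k=H_k\widetilde W_m\in X,\qquad\widetilde S_k=\log\|H_k\widetilde W_m\|,
\]
and let ${\mathcal G}_m=\sigma(\widetilde W_m,\ep_{m+1},\ep_{m+2},\dots)$. Let $n$ be large and $\ell=[n^{1/3}]$. We apply Lemma \ref{L1} and \eqref{doob} conditionally on $\ep_1,\dots,\ep_m$. Since $\ell^{-2}+\ell n^{-9/10}\ll n^{-11/20}$, there is an event $B\in{\mathcal G}_m$ with $\PP(B)\ll n^{-11/20}$ that has the two following properties. First, outside $B$,
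\begin{equation}\label{R1}
\max_{m\le k\le m+\ell}|\widetilde S_k|+\sup_{k\ge m}\big(\log\|H_k\|-\widetilde S_k\big)\le n^{9/20}.
\end{equation}
Second, for each $(h,\bar x)$ there is an event $B'$ with $\PP(B')\ll{\rm e}^{-\beta\ell}$ such that, outside $B\cup B'$ and for all $k,k'\ge m+\ell$,
\begin{equation}\label{R2}
\big|(S_{k',h}-S_{k,h})-(\widetilde S_{k'}-\widetilde S_k)\big|\le\eta_n,\qquad\dist(A_k\bar x,\widetilde W_k)\le\eta_n .
\end{equation}
Here $(\eta_n)$ is a deterministic sequence tending to $0$. The same holds with $W_0$ in place of $h$ and $\bar x$.

\begin{Comment}\label{comm}
In \cite{CDMP}, the increments are replaced by $m$-dependent variables, and the error is measured in ${\mathbb L}^1$. Under a second moment, the resulting bound is $o(n/m)$, which is useless at frequencies of order $1$. In Lemma \ref{L3} we therefore modify the product only at the frozen blocks. Each of them costs a probability $O(\ell^{-2})$, where $\ell$ is its length. We also freeze an arbitrary matrix on the left of the product, so that the local estimate holds conditionally on ${\mathcal G}_m$. By \eqref{R2}, survival after time $m+\ell$ with a bounded final height essentially forces an event of ${\mathcal G}_m$, of probability $O(n^{-1/2})$. The error $o(n^{-1/2})$ of the local estimate is multiplied by this probability. This is why no rate of convergence, and hence no additional moment, is needed.
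\end{Comment}

\noindent{\it Step 1. Construction of $\rho$.} We prove that the limit \eqref{rho} exists and that
\begin{equation}\label{rhon}
\sqrt n\,\rho_n(f)\longrightarrow c_0\,\rho(f).
\end{equation}
For $w\in X$ and $y\ge0$, let
\[
U(w,y)=\E\sum_{0\le k<\tau_{w,y}}f(A_kw,y+S_{k,w}),\qquad\overline U(w,t)=\int_0^tU(w,y)\,dy,
\]
and put $U(w,y)=0$ for $y<0$. By Lemma \ref{L2}(i), $U$ is bounded. We first show that
\begin{equation}\label{osc}
\sup_{w,w'}\big|\overline U(w,t)-\overline U(w',t)\big|=o(t)\qquad\text{as }t\to\infty .
\end{equation}

Let $0<\eta<1/4$ and $\dist(w,w')\le\eta^2$. On the event $\{K_w\le1/(4\eta)\}$, inequality \eqref{lip} gives $|S_{k,w}-S_{k,w'}|\le\eta$ and $\dist(A_kw,A_kw')\le\eta$ for all $k$. In particular $\tau_{w',y}\le\tau_{w,y+\eta}$ on this event, and we can compare the two sums term by term, using the uniform continuity of $f$ and Lemma \ref{L2}(i). On the complementary event we use the Cauchy-Schwarz inequality, Lemma \ref{L2}(i) and Lemma \ref{L1}(i). We obtain
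\[
U(w',y)\le U(w,y+\eta)+\kappa(\eta),
\]
where $\kappa(\eta)\to0$ as $\eta\to0$, uniformly in $w$, $w'$ and $y$. Integrating and exchanging $w$ and $w'$, we get $|\overline U(w,t)-\overline U(w',t)|\le C+t\kappa(\eta)$.

Now let $w$ be arbitrary, and apply the Markov property at a fixed time $m$. If $y>b+\max_{k\le m}|S_{k,w}|$, the walk is neither killed nor in the support of $f$ up to time $m$. Moreover, translating $y$ by $S_{m,w}$ changes the integral over $[0,t]$ by at most $2\|U\|_\infty|S_{m,w}|$. Hence
\[
\big|\overline U(w,t)-\E\,\overline U(A_mw,t)\big|\le C_m
\]
for all $w$ and $t$. By \eqref{contr}, $\dist(A_mw,A_mw')\le\eta^2$ with a probability tending to $1$ as $m\to\infty$, uniformly in $(w,w')$. Since $\overline U(w,t)\ll t$, we get \eqref{osc} by letting $t\to\infty$, then $m\to\infty$, then $\eta\to0$.

Next, fix $t\ge1$. Let $T_0=0$ and $T_{i+1}=\inf\{k>T_i:S_k<S_{T_i}-t\}$. These times are finite, and $D_{T_i}=0$. We claim that, given the past up to time $T_i$,
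\[
\text{the conditional mean of }\sum_{T_i\le k<T_{i+1}}F(W_k,D_k)\ \text{ lies in }\ \big[\,\overline U(W_{T_i},t),\ \overline U(W_{T_i},t)+b\|U\|_\infty\big].
\]
To see this, use \eqref{refl} for the walk started afresh at $T_i$. The heights $y\le t$ contribute exactly $\overline U(W_{T_i},t)$, and the heights $y>t+b$ contribute nothing. Also, by Lemma \ref{L2}(ii), the conditional mean of $L_{T_{i+1}}-L_{T_i}$ is at most $t+\omega(t)$.

Let $I=\min\{i:T_i>n\}$. The event $\{I>i\}$ is determined at time $T_i$, and $t(I-1)\le L_n\le L_{T_I}$. Therefore
\[
t\,(\E I-1)\le\E L_n\le(t+\omega(t))\,\E I
\]
and
\[
\E I\,\inf_w\overline U(w,t)\le\E\sum_{k<T_I}F(W_k,D_k)\le\E I\,\Big(\sup_w\overline U(w,t)+b\|U\|_\infty\Big).
\]
For $n<k<T_I$ we have $S_k\ge-L_n-t$, so only the heights $y\in[L_n,L_n+t+b]$ contribute to \eqref{refl}. By the Markov property at time $n$, these indices $k$ contribute at most $(t+b)\|U\|_\infty$ to the last expectation. Since $\E L_n\to\infty$, every limit point of $\sum_{k\le n}\rho_k(f)/\E L_n$ lies between
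\[
\frac{\inf_w\overline U(w,t)}{t+\omega(t)}\qquad\text{and}\qquad\frac{\sup_w\overline U(w,t)+b\|U\|_\infty}{t}\,.
\]
By \eqref{osc} and $\omega(t)=o(t)$, the difference of these two bounds tends to $0$ as $t\to\infty$. Hence $\sum_{k\le n}\rho_k(f)/\E L_n$ and $\overline U(w,t)/t$ converge to a common limit, which we call $2\rho(f)/s^2$. By \eqref{EL}, $n^{-1/2}\sum_{k\le n}\rho_k(f)\to2c_0\rho(f)$. Since $\rho_n(f)$ is nonincreasing, \eqref{rhon} follows from the monotone density theorem. The functional $\rho$ is linear and positive, so it is a Radon measure. It is carried by $X\times[0,\infty)$.

\medskip

\noindent{\it Step 2. The law of the starting height.} Define a finite measure $\pi_p$ on $\R$ by
\[
\pi_p(\phi)=\sqrt p\ \E\Big(F(W_p,D_p)\,\phi\Big(\frac{-S_p}{s\sqrt p}\Big)\Big).
\]
Since $S_p\le D_p$, it is carried by $[-b/(s\sqrt p),\infty)$. By \eqref{rhon}, its mass tends to $c_0\rho(f)$. We show that
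\begin{equation}\label{ray}
\pi_p\longrightarrow c_0\,\rho(f)\,\psi(u)\,du\qquad\text{weakly as }p\to\infty.
\end{equation}
We may assume that $\rho(f)>0$. Fix $t>0$, and let $m=[tp]$, $\ell=[p^{1/3}]$ and $n=m+\ell+p$. Then $D_n=\max(D',\Delta)$, where
\[
D'=\max_{m+\ell\le k\le n}(S_n-S_k)\ge0,\qquad\Delta=S_n-S_{m+\ell}+D_{m+\ell}.
\]
Consequently
\[
F(W_n,D')\,\ind_{\Delta\le0}\le F(W_n,D_n)\le F(W_n,D')\,\ind_{\Delta\le b}.
\]
Restart the walk at time $m$, with $p$ in the role of $n$ in \eqref{R2}, and let $\widetilde D=\max_{m+\ell\le k\le n}(\widetilde S_n-\widetilde S_k)$. The triple $(\widetilde W_n,\widetilde D,\widetilde S_n-\widetilde S_{m+\ell})$ is distributed as $(W_p,D_p,S_p)$ and is independent of $D_m$. Note that $|D_{m+\ell}-D_m|\le2\max_{m\le k\le m+\ell}|S_k-S_m|$. By \eqref{R2} and \eqref{doob}, outside an event of probability $o(p^{-1/2})$ we have
\[
\big|\Delta-(\widetilde S_n-\widetilde S_{m+\ell}+D_m)\big|\le3p^{9/20},\qquad
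\big|F(W_n,D')-F(\widetilde W_n,\widetilde D)\big|\le o(1)\,\ind_{\widetilde D\le b+1}.
\]
In view of \eqref{Dn}, $\sqrt p\,\rho_n(f)$ lies, up to $o(1)$, between the two numbers
\[
\int\PP\big(D_m\le s\sqrt p\,u\pm4p^{9/20}\big)\,d\pi_p(u).
\]
By \eqref{ip}, the distribution function of $D_m/(s\sqrt p)$ converges uniformly to that of $\sqrt t\,|{\mathcal N}|$. Comparing with \eqref{rhon}, we find
\[
\int\PP\big(\sqrt t\,|{\mathcal N}|\le u\big)\,d\pi_p(u)\longrightarrow\frac{c_0\rho(f)}{\sqrt{1+t}}\,.
\]
Let $R$ be independent of ${\mathcal N}$, with values in $[0,\infty]$, and with law a limit point of $\pi_p/(c_0\rho(f))$. Then $\PP(R\ge\sqrt t\,|{\mathcal N}|)=(1+t)^{-1/2}$ for every $t>0$. This forces $0<R<\infty$ and determines the law of $\log R-\log|{\mathcal N}|$. The characteristic function of $\log|{\mathcal N}|$ is $\pi^{-1/2}2^{{\rm i}\xi/2}\Gamma((1+{\rm i}\xi)/2)$, which never vanishes. So the law of $R$ is determined. The density $\psi$ satisfies the same identity, because $\E\,{\rm e}^{-t{\mathcal N}^2/2}=(1+t)^{-1/2}$. This proves \eqref{ray}.

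\medskip

\noindent{\it Step 3. Starting far from the barrier.} We prove that, for all $y,r\ge0$,
\begin{equation}\label{up1}
\PP\big(\tau_{h,y}>n,\ y+S_{n,h}\in[r,r+1]\big)\ll(1+r)/n,
\end{equation}
and that, for each $a>0$,
\begin{equation}\label{far}
n\,\E\big(f(A_n\bar x,y+S_{n,h});\tau_{h,y}>n\big)=\frac{c_0}s\,\rho(f)\,\psi\Big(\frac y{s\sqrt n}\Big)+o(1),
\end{equation}
uniformly in $h$, $\bar x$ and $y\ge a\sqrt n$.

Fix $\delta\in(0,1/2]$, and let $m=[\delta n]$, $\ell=[n^{1/3}]$ and $p=n-m-\ell$. Restart the walk at time $m$ and define $\widetilde D$ as in Step 2. Put $Y=y+S_{n,h}$ and
\[
E_n=\{y+S_{k,h}\ge0\text{ for }m+\ell\le k\le n\}=\Big\{Y\ge\max_{m+\ell\le k\le n}(S_{n,h}-S_{k,h})\Big\}.
\]
By \eqref{R2}, the last maximum is within $\eta_n$ of $\widetilde D$ outside $B\cup B'$. Let $\gamma_m$ be the density of $s\sqrt m\,{\mathcal N}$. Since $Y=y+\log\|H_nA_mh\|$ and $A_m$ is independent of ${\mathcal G}_m$, Lemma \ref{L3} gives
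\begin{equation}\label{cond}
\PP(Y\in J\,|\,{\mathcal G}_m)=\int_J\gamma_m(z-y-\log\|H_n\|)\,dz+o(n^{-1/2}).
\end{equation}
The error is deterministic, and uniform over all ${\mathcal G}_m$-measurable intervals $J$ of bounded length. Taking $\delta=1/2$, we obtain, for $n$ large,
\[
\PP(E_n,\ Y\in[r,r+1])\ll\PP(B')+n^{-1/2}\big(\PP(B)+\PP(\widetilde D\le r+2)\big).
\]
Together with \eqref{Dn}, this proves \eqref{up1}.

Now let $\delta$ be arbitrary, and set $I_n=\E(f(A_n\bar x,Y);E_n)$. By \eqref{cond}, the event $B\cap\{|Y|\le b\}$ has probability $o(1/n)$. Outside $B\cup B'$, we have by \eqref{R2}
\[
\big|f(A_n\bar x,Y)\ind_{E_n}-f(\widetilde W_n,Y)\ind_{Y\ge\widetilde D}\big|\le\Big(o(1)\ind_{|Y|\le b}+\|f\|_\infty\ind_{|Y-\widetilde D|\le\eta_n}\Big)\ind_{\widetilde D\le b+1}.
\]
By \eqref{cond} and \eqref{Dn}, the expectation of the right-hand side is $o(1/n)$. The functions $z\mapsto f(w,z)\ind_{z\ge r}$ can be approximated uniformly, to any given accuracy, by step functions with a bounded number of steps, and they vanish if $r>b$. So \eqref{cond} and \eqref{Dn} yield
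\[
I_n=\E\int_{\widetilde D}^\infty f(\widetilde W_n,z)\,\gamma_m(z-y-\log\|H_n\|)\,dz+o(1/n).
\]
We have $\|\gamma_m\|_\infty=O(n^{-1/2})$ and $\|\gamma_m'\|_\infty=O(1/n)$. By \eqref{R1}, outside $B$, $\log\|H_n\|$ is within $n^{9/20}$ of $\widetilde S_n-\widetilde S_{m+\ell}$. Using \eqref{Dn} once more,
\[
I_n=\E\big(F(W_p,D_p)\,\gamma_m(y+S_p)\big)+o(1/n)=\frac1{\sqrt p}\int\gamma_m(y-s\sqrt p\,u)\,d\pi_p(u)+o(1/n).
\]
The functions $u\mapsto\sqrt n\,\gamma_m(y-s\sqrt p\,u)$ are bounded and Lipschitz, uniformly in $n$ and $y$. Hence \eqref{ray} gives
\[
nI_n=\frac{c_0}s\,\rho(f)\,\psi_\delta\Big(\frac y{s\sqrt n}\Big)+o(1)
\]
uniformly in $(h,\bar x,y)$. Here $\sqrt{1-\delta}\,\psi_\delta$ is the density of $\sqrt{1-\delta}\,R+\sqrt\delta\,{\mathcal N}$, where $R$ has density $\psi$ and is independent of ${\mathcal N}$. Note that $\psi_\delta\to\psi$ uniformly as $\delta\to0$.

It remains to restore the barrier before time $m+\ell$. By the Markov property at that time, \eqref{up1} and \eqref{doob}, for $y\ge a\sqrt n$,
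\[
0\le I_n-\E\big(f(A_n\bar x,Y);\tau_{h,y}>n\big)\ll\frac1n\,\PP(\tau_{h,y}<m+\ell)\ll\frac{m+\ell}{a^2n^2}\,,
\]
with constants that do not depend on $\delta$. Letting $n\to\infty$ and then $\delta\to0$ proves \eqref{far}.

\medskip

\noindent{\it Step 4. Proof of \eqref{cllt} and \eqref{upper}.} As in \cite{DW,GQX2}, we apply the Markov property at time $n_1=[n/2]$. Then \eqref{upper} follows at once from \eqref{tail} and \eqref{up1}.

For \eqref{cllt}, we use \eqref{far} for the last $n-n_1$ steps on the event $\{y+S_{n_1,h}\ge a\sqrt n\}$, and \eqref{up1} on its complement. By \eqref{cclt},
\[
\sqrt n\,\PP(\tau_{h,y}>n_1,\ y+S_{n_1,h}<a\sqrt n)\ll(1+y)(a^2+o(1)).
\]
Using also \eqref{tail}, and letting $n\to\infty$ and then $a\to0$, we see that the left-hand side of \eqref{cllt} equals
\[
2^{3/2}\,\frac{c_0}s\,\rho(f)\,\sqrt{n_1}\ \E\Big(\psi\Big(\frac{y+S_{n_1,h}}{s\sqrt{n_1}}\Big);\tau_{h,y}>n_1\Big)+(1+y)\,o(1).
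\]
We apply \eqref{cclt} with $\phi=\psi$. Since $\int\psi^2=\sqrt\pi/4$, the constant in front of $V(h,y)\rho(f)$ is $2^{3/2}c_0^2\sqrt\pi/(4s)=2/(\sqrt{2\pi}s^3)$, as required.

\medskip

\noindent{\it Step 5. Proof of \eqref{exit} and of $\rho\ne0$.} Translating $f$ upwards in the variable $z$ increases $F$, and hence increases $\rho(f)$ by \eqref{rhon}. So an upward translation cannot decrease the $\rho$-measure of a Borel set. Since $\rho$ is locally finite and the translates of a graph are disjoint, the graph of any continuous function $X\to\R$ is $\rho$-null.

For $g\in G$, let $C_g=\{(w,z):z+\log\|gw\|<0\}$. Its boundary is $\rho$-null, and its intersection with $X\times[0,\infty)$ is bounded. We have
\[
\PP(\tau_{h,y}=n+1)=\int_G\PP\big(\tau_{h,y}>n,\ y+S_{n,h}+\log\|gh_n\|<0\big)\,d\mu(g).
\]
Fix $g$ and $\bar x$, and apply Lemma \ref{L1}(ii) to $h$ and to $\bar x$. Outside an event of probability $O({\rm e}^{-\beta n})$, the number $\|gh_n\|$ is within $O({\rm e}^{-\alpha n})$ of $\|gw\|$, where $w=A_n\bar x\in X$. Approximating $\ind_{C_g}$ from above and below by continuous functions, we deduce from \eqref{cllt} that $n^{3/2}$ times the integrand equals
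\[
c_0s^{-2}\,V(h,y)\,\rho(C_g)+(1+y)\,o(1).
\]
By \eqref{upper}, the same quantity is $\ll(1+y)(1+\log N(g))^2$, which is $\mu$-integrable. By dominated convergence,
\[
n^{3/2}\,\PP(\tau_{h,y}=n+1)=c_0s^{-2}\,V(h,y)\int_G\rho(C_g)\,d\mu(g)+(1+y)\,o(1).
\]
Fix $y$ so large that $V(h,y)>0$, sum over $n$, and compare with \eqref{cclt} for $\phi=1$. This gives $\int\rho(C_g)\,d\mu(g)=s^2/2$. Hence $\rho\ne0$, and \eqref{exit} holds. \qed

\section{Technical lemmas}\label{TL}

Lemma \ref{L1} depends only on \eqref{contr} and \eqref{reg}. The other two lemmas also use Step 0 of the proof of Theorem \ref{T1}.

We begin with two elementary remarks. For each nonzero matrix $H$ there is a unit vector $e$ such that $\|Hw\|\ge\|H\|\,|\langle e,w\rangle|$ for all $w$. So \eqref{reg} gives
\begin{equation}\label{Hw}
\PP\big(\|HW_0\|\le{\rm e}^{-t}\|H\|\big)\ll t^{-2},\qquad t>0,
\end{equation}
uniformly in $H$, and the same holds for $\nu^*$. Next, two lines have unit vectors $w,w'$ with $\|w-w'\|\le\sqrt2\,\dist(w,w')$. Hence, for $H\in G$,
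\begin{equation}\label{lip}
\max\Big(\Big|\frac{\|Hw'\|}{\|Hw\|}-1\Big|,\ \dist(Hw,Hw')\Big)\le\sqrt2\,\dist(w,w')\,\frac{\|H\|}{\|Hw\|}\,.
\end{equation}

\begin{Lemma}\label{L1}
The following hold uniformly in $h\in\M$ and $\bar x\in X$.

(i) $\PP(\log K_h>t)\ll t^{-2}$ for $t>0$.

(ii) Outside an event of probability $O({\rm e}^{-\beta\ell})$, every $d\times d$ matrix $H$ satisfies
\[
\big|\,\|Hh_\ell\|-\|HW_\ell\|\,\big|\ll{\rm e}^{-\alpha\ell}\|H\|.
\]

(iii) For $\ell$ large, there is an event $B_\ell$, independent of the choice of $(h,\bar x)$, with $\PP(B_\ell)\ll\ell^{-2}$ and the following property. Outside the union of $B_\ell$ and an event of probability $O({\rm e}^{-\beta\ell})$,
\[
\sup_{k\ge\ell}\Big(\big|(S_{k,h}-S_{\ell,h})-(S_k-S_\ell)\big|+\dist(A_k\bar x,W_k)\Big)\ll{\rm e}^{-\alpha\ell/2}.
\]
\end{Lemma}

\noindent{\bf Proof of Lemma \ref{L1}.} (i) The image of the unit ball by $h$ contains a unit vector $x$, and $K_h\le K_x$. Let $T$ be the first $k$ such that $\|A_kx\|<{\rm e}^{-t}\|A_k\|$. Fix $n$, let $W_n^*$ have law $\nu^*$ and be independent of the matrices, and define $W_k^*=\ep_{k+1}^\top\cdots\ep_n^\top W_n^*\in X$ for $k<n$. Then $W_k^*$ has law $\nu^*$ and is independent of $\ep_1,\dots,\ep_k$. Moreover $W_0^*=A_k^\top W_k^*$ in $X$. On $\{T=k\}$,
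\[
|\langle W_0^*,x\rangle|=\frac{|\langle W_k^*,A_kx\rangle|}{\|A_k^\top W_k^*\|}\le{\rm e}^{-t}\,\frac{\|A_k\|}{\|A_k^\top W_k^*\|}\,.
\]
By \eqref{Hw}, there is a constant $t_0$ such that the last ratio is at most ${\rm e}^{t_0}$ with probability at least $1/2$, conditionally on $\ep_1,\dots,\ep_k$. Summing over $k\le n$, we get, for $t>t_0$,
\[
\PP(T\le n)\le2\,\PP\big(|\langle W_0^*,x\rangle|\le{\rm e}^{t_0-t}\big)\ll(t-t_0)^{-2}.
\]
It remains to let $n\to\infty$.

(ii) Apply \eqref{contr} to $W_0$ and each nonzero column of $h$. Let $P$ be the orthogonal projection on the line $W_\ell$. Outside an event of probability $O({\rm e}^{-\beta\ell})$, we have $\|h_\ell-Ph_\ell\|\le\sqrt d\,{\rm e}^{-\alpha\ell}$. Since $\|HPh_\ell\|=\|HW_\ell\|\,\|Ph_\ell\|$, the claim follows.

(iii) Let $B_\ell$ be the event that $\|H\|>{\rm e}^{\alpha\ell/2}\|HW_\ell\|$ for one of the matrices $H=\ep_k\cdots\ep_{\ell+1}$, $k\ge\ell$. By (i), $\PP(B_\ell)\ll\ell^{-2}$. Outside $B_\ell$, the first term is controlled by (ii), and the second by \eqref{contr} and \eqref{lip}. \qed

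\medskip

For an interval $J$, let $Q_{h,y}(J)=\#\{0\le k<\tau_{h,y}:\ y+S_{k,h}\in J\}$.

\begin{Lemma}\label{L2}
(i) For every $b>0$, $\sup_{h,y}\E\big(Q_{h,y}([0,b])^2\big)<\infty$.

(ii) There is a function $\omega\ge1$ such that $\omega(y)\ll1+y$, $\omega(y)/y$ decreases to $0$ as $y\to\infty$, and
\[
\E\big(|y+S_{\tau_{h,y},h}|;\ \tau_{h,y}<\infty\big)\le\omega(y).
\]

(iii) For all $y,r\ge0$, $\E\,Q_{h,y}([r,r+1])\ll1+\min(y,r)$.
\end{Lemma}

\noindent{\bf Proof of Lemma \ref{L2}.} By \eqref{ip}, there is $n_1$ such that $\PP(S_{n_1,h}<-b)\ge1/3$ for all $h$. So each visit to $[0,b]$ is followed by the exit within $n_1$ steps with conditional probability at least $1/3$. Hence $\PP(Q_{h,y}([0,b])>jn_1)\le(2/3)^j$, which proves (i).

We keep the notations $\tau$, $Y_k$, $Z_k$ of the proof of Theorem \ref{T1}, and write $\E_k$ for the conditional expectation given $\ep_1,\dots,\ep_k$. Let
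\[
q_n(r)=\E\,\#\{k<\tau\wedge n:\ Y_k\in[r,r+1]\},\qquad O_n=\E(|Y_\tau|;\tau\le n)<\infty .
\]
The function $\theta(z)=\min(z,r)=(z+r-|z-r|)/2$ is concave, so $\Delta_k=\theta(Z_k)-\E_k\theta(Z_{k+1})$ is nonnegative. By \eqref{ip}, we can choose $n_0$ such that $\E|S_{n_0,h}|\ge2\|\chi\|_\infty+4$ for all $h$. On $\{Y_k\in[r,r+1]\}$ we then have
\[
\E_k\sum_{i=k}^{k+n_0-1}\Delta_i=\frac12\big(\E_k|Z_{k+n_0}-r|-|Z_k-r|\big)\ge1 .
\]
With the bounded stopping time $T=(\tau\wedge n)+n_0$, it follows that
\begin{equation}\label{green}
q_n(r)\le n_0\,\E\sum_{i<T}\Delta_i=n_0\big(\theta(Z_0)-\E\theta(Z_T)\big)\ll1+\min(y,r)+O_n .
\end{equation}

Let $e_j=\E(\log N(\ep_1)-j)^+$. The second moment assumption says that $\sum_{j\ge0}e_j<\infty$. Decomposing according to the position just before the exit, we get $O_n\le\sum_{j\ge0}q_n(j)e_j$. We bound the terms $j\le j_0$ by (i) and the others by \eqref{green}:
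\[
O_n\le C_{j_0}+C\sum_{j>j_0}\big(1+\min(y,j)+O_n\big)e_j ,
\]
where $C$ does not depend on $j_0$. Choose $j_0$ such that $C\sum_{j>j_0}e_j\le1/2$. Then
\[
O_n\le\omega(y):=C'\Big(1+\sum_{j\ge0}\min(y,j)\,e_j\Big)
\]
for some $C'\ge1$, and (ii) follows by letting $n\to\infty$.

Inserting this bound in \eqref{green} gives $\E\,Q_{h,y}([r,r+1])\ll1+y$. Applying the latter at the first visit to $[r,r+1]$ gives the bound $1+r$, which proves (iii). \qed

\medskip

The last lemma is where the blocking of \cite{Ji,CDMP} enters. The uniformity in $H$ is essential in \eqref{cond}.

\begin{Lemma}\label{L3}
Let $\gamma_m$ be the density of $s\sqrt m\,{\mathcal N}$, and let $b>0$. As $m\to\infty$,
\[
\PP\big(\log\|HA_mh\|-\log\|H\|\in J\big)=\int_J\gamma_m(z)\,dz+o(m^{-1/2}),
\]
uniformly in $H\in G$, in $h\in\M$ and in the intervals $J$ of length at most $b$.
\end{Lemma}

\noindent{\bf Proof of Lemma \ref{L3}.} Let $\zeta_m=\log\|HA_mh\|-\log\|H\|$. By Lemma \ref{L1}(ii) and \eqref{Hw}, $(\zeta_m-S_{m,h})/\sqrt m$ tends to $0$ in probability, uniformly in $(H,h)$. So, by \eqref{ip},
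\begin{equation}\label{cltH}
\zeta_m/\sqrt m\ \text{ converges in law to }s{\mathcal N},\text{ uniformly in }(H,h).
\end{equation}
Define
\[
\varphi_m(t)=\sup_{H\in G,\,h\in\M}\big|\E\,{\rm e}^{{\rm i}t\log\|HA_mh\|}\big| .
\]
Conditioning on the last matrix shows that $\varphi_m(t)$ is nonincreasing in $m$. Fix $T\ge1$. From now on $|t|\le T$, and the constants may depend on $T$.

\smallskip

{\it Freezing a block.} Write $A_{m+\ell+k}=A''A'A$, where $A$, $A'$ and $A''$ are products of $m$, $\ell$ and $k$ consecutive matrices. Let $W'=A'W_0\in X$. It has law $\nu$ and is independent of $(A,A'')$. We apply Lemma \ref{L1}(ii) conditionally on $A$, and \eqref{Hw} conditionally on $A''$. Outside an event of probability $O(\ell^{-2})$, we get
\[
\log\|HA''A'Ah\|=\log\|HA''W'\|+\log\|A'Ah\|+O({\rm e}^{-\alpha\ell/2}).
\]
Given $(A',W_0)$, the two terms on the right are independent. Their conditional characteristic functions are bounded by $\varphi_k(t)$ and $\varphi_m(t)$. Hence $\varphi_{m+\ell+k}(t)\le\varphi_m(t)\varphi_k(t)+C\ell^{-2}$, and by induction on $j$,
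\begin{equation}\label{block}
\varphi_{j(k+\ell)}(t)\le\varphi_k(t)^j+Cj\ell^{-2}.
\end{equation}

\smallskip

{\it One free block.} We claim that there are $\theta\in(0,1)$ and $k_0\ge1$ such that
\begin{equation}\label{one}
\varphi_k(t)\le\theta\qquad\text{whenever }0<|t|\le T\text{ and }k\ge k_0/t^2 .
\end{equation}
By \eqref{cltH}, $\varphi_{\lceil t^{-2}\rceil}(t)\to{\rm e}^{-s^2/2}$ as $t\to0$. This settles the case $|t|\le t_0$, for some $t_0>0$.

For $t_0\le|t|\le T$ we use cross-ratios, in the spirit of the non-arithmeticity arguments of Benoist \cite{Be} and Guivarc'h and Urban \cite{GU}. Let $M_1,M_2,M_1',M_2'$ be independent copies of $A_k$. Two applications of the Cauchy-Schwarz inequality give
\[
\big|\E\,{\rm e}^{{\rm i}t\log\|HA_{2k}h\|}\big|^4\le\E\cos(t\log\Xi_k),\qquad
\Xi_k=\frac{\|HM_1'M_1h\|\,\|HM_2'M_2h\|}{\|HM_1'M_2h\|\,\|HM_2'M_1h\|}\,.
\]
Apply Lemma \ref{L1}(ii) to $M_jh$, and the same lemma for $\mu^*$ to $(HM_i')^\top$. We obtain independent variables $w_1,w_2$ with law $\nu$ and $v_1,v_2$ with law $\nu^*$ such that, outside an event of probability $O({\rm e}^{-\beta k})$,
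\[
\frac{\|HM_i'M_jh\|}{\|HM_i'\|\,\|M_jh\|}=|\langle v_i,w_j\rangle|+O({\rm e}^{-\alpha k}),\qquad i,j\in\{1,2\}.
\]
By \eqref{reg}, these scalar products are almost surely nonzero. So $\Xi_k$ converges in law, uniformly in $(H,h)$, to
\[
\Xi=\frac{|\langle v_1,w_1\rangle\langle v_2,w_2\rangle|}{|\langle v_1,w_2\rangle\langle v_2,w_1\rangle|}\,.
\]
Since $t\mapsto\E\cos(t\log\Xi)$ is continuous, it suffices to show that it is less than $1$ for $t\ne0$.

Otherwise $t\log\Xi\in2\pi{\mathbb Z}$ almost surely. By continuity, this holds for all points of the supports at which the four scalar products are nonzero. By \eqref{reg}, neither $\nu$ nor $\nu^*$ charges a proper subspace. Fix $w$ in the support of $\nu$. We can choose a basis $u_1,\dots,u_d$ in the support of $\nu^*$ with $\langle u_i,w\rangle\ne0$ for all $i$. As $\nu$ has no atom, its support contains lines $w'\ne w$ arbitrarily close to $w$. The numbers $\langle u_i,w'\rangle/\langle u_i,w\rangle$ are then close to $1$, and the logarithms of their quotients belong to $(2\pi/t){\mathbb Z}$. So these numbers are all equal, and $w'$ is proportional to $w$. This contradiction proves \eqref{one}.

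\smallskip

{\it Conclusion.} For $t\ne0$ and $m$ large, take
\[
k=\lceil k_0/t^2\rceil,\qquad\ell=[m^{3/4}/2],\qquad j=\min\big([m/(2k)],[m^{1/4}]\big).
\]
Then $j(k+\ell)\le m$. By \eqref{block} and \eqref{one}, there is $c>0$ such that
\[
\varphi_m(t)\ll{\rm e}^{-cmt^2}+m^{-5/4},\qquad|t|\le T .
\]
With \eqref{cltH} and dominated convergence, this gives
\[
\sup_{H,h}\ \sqrt m\int_{-T}^T\big|\E\,{\rm e}^{{\rm i}t\zeta_m}-{\rm e}^{-s^2mt^2/2}\big|\,dt\longrightarrow0 .
\]
We finish by Stone's method \cite{St}. For every interval $J$ there are continuous integrable functions $q_-\le\ind_J\le q_+$, with Fourier transforms supported in $[-T,T]$ and with $\int(q_+-q_-)=4\pi/T$ (Selberg's functions, see \cite{Va}). By Fourier inversion, $\E q_\pm(\zeta_m)=\int q_\pm\gamma_m+o(m^{-1/2})$, uniformly in $H$, $h$ and $|J|\le b$. Moreover $\int(q_+-q_-)\gamma_m\le4\pi/(Ts\sqrt{2\pi m})$. Letting $m\to\infty$ and then $T\to\infty$ proves the lemma. \qed

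\end{document}
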